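\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,22cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{hyp}[theor]{Hypothesis}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Mo}{\mathbb M_0^{\rm sym}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Bc}{\mathcal B}
\newcommand{\af}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\gf}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Div}{\operatorname{div}}
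\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\fl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Homogenization of Brownian suspensions]{Homogenization of Brownian suspensions at fixed volume fraction and the zero-shear viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider rigid particles in a steady Stokes fluid that translate and rotate under the flow, thermal noise, and a short-range repulsion, with exact many-body hydrodynamic interactions. At a small but fixed volume fraction, we prove that the linear response of the mean flow to a macroscopic force homogenizes, uniformly over all times up to and including the steady state. The limit is a Stokes equation with memory. Static homogenization only gives its instantaneous viscosity. The steady viscosity is given by a different corrector problem, in which the corrector must preserve the equilibrium law of the particles. For spheroids, we show that the two viscosities differ, we derive the flow-induced alignment from the dynamics, and we deduce that an ensemble-averaged swimming stress can lower the viscosity by an arbitrary amount.
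\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
The effective viscosity of a suspension is well understood when the particles are frozen. Duerinckx and Gloria~\cite{DG} proved that the Stokes equation with a stationary ergodic array of rigid inclusions homogenizes. With Bernou~\cite{BDG}, they extended this to swimmers and showed that activity can lower the viscosity. In these works the law of the microstructure is an input: in~\cite{BDG}, positions follow a fixed point process, and the response of orientations to the strain is prescribed. In reality the flow creates the microstructure. Coupling homogenization with this evolution beyond the dilute regime is singled out as a main open problem in~\cite{BDG} and in~\cite[Section~1.1]{D}.

The dynamical results that we know of concern vanishing volume fractions. H\"ofer and Schubert~\cite{HS} captured Einstein's correction for sedimenting spheres, and Duerinckx~\cite{D} derived Doi-type models for non-Brownian particles. Mean-field descriptions already fail at the next order~\cite{HMS,GVH}. For Brownian particles, H\"ofer, Leocata, and Mecherbet~\cite{HLM} obtained the elastic stress of the Doi model, with fixed centers and with orientations that do not interact hydrodynamically.

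Here we keep the volume fraction fixed, we let the particles move, and we make no approximation of their hydrodynamic interactions. We start from the many-particle Smoluchowski equation of colloid physics and study its linear response at equilibrium, which is what defines the linear viscoelastic moduli and the zero-shear viscosity. We prove that this response obeys a local constitutive law in the macroscopic limit, and that this limit commutes with the long-time limit.

There are three restrictions. The forcing is infinitesimal, so nonlinear effects such as shear thinning are not addressed. The density is below a constant, which does not depend on the size of the system. Finally, a repulsive barrier keeps the particles apart, in line with the hardcore assumption of~\cite{DG,BDG}.

\subsection{Hydrodynamic model for Brownian suspensions}
Let $d\ge3$. We use microscopic units, in which the solvent viscosity and the thermal energy equal one. The container is the torus $\T_L$ of side $L=1/\e$.

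\begin{hyp}[Particles]\label{hyp}$ $
\begin{enumerate}[(a)]
\item \emph{Shape:} $I\Subset B_{1/4}$ is a Lipschitz domain containing $0$, with connected complement.
\item \emph{Repulsion:} The pair potential is $-\log m$, where $m:\R^d\to[0,1]$ is radial and nondecreasing in $|x|$, vanishes exactly for $|x|\le1$, equals $1$ for $|x|\ge2$, and $m^{1/4}$ is Lipschitz.
\end{enumerate}
\end{hyp}

A particle has a position $x$ and an orientation $\omega_x\in SO(d)$, and occupies $I_x=x+\omega_xI$. We denote the particle also by $x$, in which case $dx$ includes the Haar probability measure. A configuration $Z$ is a set of particles, and $\tau_yZ$ is its translate by $-y$. The equilibrium law $\pi_L$ has density proportional to $\prod_{\{x,x'\}\subset Z}m(x-x')$ with respect to the Poisson process of intensity $z$ on $\T_L$. For small $z$ it has an infinite-volume limit $\pi$, whose volume fraction is of order $z$. We write $\E_L$ and $\E$ for the expectations.

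Fix a smooth radial mollifier $\chi$ supported in $I$. For a vector field $e$ and a function $\Phi(Z)$, set
\[\tilde e:=\chi*e,\qquad\beta_x(e):=\big(\tilde e(x),(\nabla\tilde e)^{\rm skew}(x)\big),\qquad\partial_e\Phi:=\sum_{x\in Z}\beta_x(e)\cdot\nabla_x\Phi,\]
where $\nabla_x$ collects the derivatives under translations and rotations of the particle $x$. If $e$ is rigid in $I_x$, then $\beta_x(e)$ consists of the translational and angular velocities of that particle. Let
\[\mathcal V(Z):=\Big\{v\in H^1(\T_L)^d:\ \Div v=0,\ \int v=0,\ \D(v)=0\text{ in }\textstyle\bigcup_{x\in Z}I_x\Big\}.\]
Given a macroscopic force $h\in L^2(\T_1)^d$ with zero mean, define $u^h,\gf\Phi\in\mathcal V(Z)$ by
\begin{equation}\label{eq:stokes}
2\int\D(u^h):\D(v)=\int\e h(\e\cdot)\cdot v,\qquad2\int\D(\gf\Phi):\D(v)=\partial_v\Phi,\qquad\forall v\in\mathcal V(Z).
\end{equation}
Thus $u^h$ is the Stokes flow driven by $h$ with freely suspended particles, and $\gf\Phi$ is the flow generated by the forces and torques $\nabla_x\Phi$. Under the force $\delta h$, the density $F$ of the law of the particles with respect to $\pi_L$ solves the Smoluchowski equation
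\[\tfrac d{dt}\E_L[F\Psi]=\E_L[F\,\partial_u\Psi]\quad\forall\Psi,\qquad u=\delta u^h-\gf\log F,\]
where $-\gf\log F$ is the flow due to the Brownian and repulsive forces~\cite{Ba}. We start from $F=1$ and linearize in $\delta$. Writing $F\simeq1+\delta\Phi$, the linear response solves
\begin{equation}\label{eq:lin}
\tfrac d{dt}\E_L[\Phi\Psi]=\E_L[\partial_u\Psi]\quad\forall\Psi,\qquad u=u^h-\gf\Phi,\qquad\Phi|_{t=0}=0.
\end{equation}
We use the Hilbert norms $\|u\|_L^2:=2\E_L[\fint|\D(u)|^2]$ and $\|\Phi\|_L^2:=L^{-d}\E_L[|\Phi|^2]$. The operator $\gf$ is defined on bounded functions with bounded gradient, and is closable since $\pi_L$ has a positive continuous density on the open set of admissible configurations. With $\gf$ denoting its closure, \eqref{eq:lin} reads $u(t)=e^{-t\gf\gf^*}u^h$. In particular, the steady state $u(\infty)$ exists. The macroscopic mean flow is
\[U_\e(t,X):=\e\,\E_L[u(t,X/\e)],\qquad t\in[0,\infty],\quad X\in\T_1.\]

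\subsection{Heuristics and relation to the physics literature}
Batchelor~\cite{Ba} showed that Brownian forces contribute to the viscosity even at vanishing shear rate: the distortion of the microstructure is small, but the resulting stress is as large as the viscous one. For non-spherical particles this already happens in the one-body problem~\cite{HL}. Formal many-body theories of this response were developed in~\cite{FJ,SC} by multiple-scattering expansions. We use a variational description instead.

Let $\Pc$ be the space of stationary matrix fields $\xi(x,Z)=\xi(\tau_xZ)$ in $L^2(\pi)$ that are curl-free, trace-free, and have zero mean. For $\xi\in E+\Pc$, with $E$ trace-free, write $\xi=\nabla v$. For a local function $g(Z)$ in the class $\Cc$ of Section~\ref{sec:der}, set
\[\af(\xi,g):=\E\big[\partial_{v-\tilde v(0)}g\big],\qquad\fl g:=\int_{\R^d}\Cov(g,\bar g\circ\tau_y)\,dy,\qquad K(\xi):=\sup_g\frac{|\af(\xi,g)|}{\fl g^{1/2}}.\]
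So $K(\xi)$ measures the rate at which the flow $v$ distorts $\pi$. For a frequency $\lambda\in[0,\infty]$ and $E\in\Mo$, the corrector problem is
\begin{equation}\label{eq:cell}
2\mu(\lambda)|E|^2:=\min\Big\{2\E[|\xi^\sym|^2]+\tfrac1\lambda K(\xi)^2:\ \xi\in E+\Pc,\ \xi^\sym=0\text{ in }\textstyle\bigcup_xI_x\Big\}.
\end{equation}
For $\lambda=\infty$ the second term is dropped, and $\mu(\infty)$ is the static effective viscosity of~\cite{DG} for the ensemble $\pi$. For $\lambda=0$ it is replaced by the constraint $\af(\xi,\cdot)=0$. In a steady flow, the corrector must thus preserve the equilibrium law, and the Brownian forces are the associated Lagrange multiplier.

\subsection{Main result}
\begin{theor}[Homogenization, uniformly in time]\label{th:main}
Let Hypothesis~\ref{hyp} hold. There is $z_0>0$, depending only on $d,I,m$, such that the following hold for $0<z\le z_0$.
\begin{enumerate}[(i)]
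\item Formula~\eqref{eq:cell} defines a finite continuous function $\mu$ on $[0,\infty]$, and
\[\mu(\lambda)=\mu(\infty)+\int_0^\infty e^{-\lambda t}G(t)\,dt\]
for some completely monotone integrable function $G$.
\item For all $h\in L^2(\T_1)^d$ with zero mean,
\[\lim_{\e\downarrow0}\ \sup_{t\in[0,\infty]}\|U_\e(t)-U(t)\|_{H^2(\T_1)}=0,\]
where $U$ is the divergence-free, mean-zero solution of
\begin{equation}\label{eq:hom}
-\Div\Big(2\mu(\infty)\D(U(t))+2\int_0^tG(t-s)\D(U(s))\,ds\Big)+\nabla P=h.
\end{equation}
The steady limit $U(\infty)$ solves the Stokes equation with viscosity $\mu(0)$.
\end{enumerate}
\end{theor}

The case $t=\infty$ states that the zero-shear viscosity of the finite system has a thermodynamic limit and is given by the Green--Kubo type formula $\mu(0)=\mu(\infty)+\int_0^\infty G$. This is the hardest case.

The core of the proof is to show that any limit of Brownian forces can be approximated by gradients of local functions, in the norm of viscous dissipation. This is an analogue of the characterization of closed forms in the nongradient method of Varadhan and Quastel~\cite{V,Q,VY}; see~\cite{BS} for lattice systems and~\cite{GGM} for a subadditive approach with Poisson equilibrium. Two features put our problem outside that theory. First, the dissipation is nonlocal: it behaves like an $\dot H^{-1}$ norm of the forces, and a cut-off that is harmless in $L^2$ need not be harmless in $\dot H^{-1}$. Second, no spectral gap is available, as hard cores can jam at arbitrarily low density (see~\cite{Ka} for disks). We deal with the first point by writing the virial stress as a sum of exact local divergences, using the cluster reflection that Dress and Krauth~\cite{DK} devised for Monte Carlo sampling. We deal with the second by a weak Poincar\'e inequality and a truncation.

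\subsection{Flow alignment and viscosity reduction}
Let $d=3$, let $I$ be a spheroid centered at $0$, and let $p_x$ be the axis of $I_x$. Fix a smooth radial function $\zeta\ge0$ supported in $B_1$ with unit mass. The steady orientation tensor is
\[Q_\e(X):=\lim_{t\uparrow\infty}\E_L\Big[\Phi(t)\sum_{x\in Z}\zeta(x-X/\e)\big(p_x\otimes p_x-\tfrac13{\rm Id}\big)\Big].\]
Its dependence on the flow is the kind of information that is postulated in~\cite{BDG}. If the particles are swimmers, kinetic theories~\cite{Ha,Sa} add the stress $\kappa Q_\e$, where $\kappa$ is the signed dipole strength. This is a closure: it retains the ensemble average of the swimming forces and neglects their fluctuations.

\begin{theor}[Spheroids]\label{th:act}
Assume that the spheroid $I$ is not a ball and that $z$ is small enough. Then $\mu(0)>\mu(\infty)$, and there is $\alpha\ne0$ such that the following hold whenever $h$ is a single Fourier mode.
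\begin{enumerate}[(i)]
\item $Q_\e\to\alpha\D(U(\infty))$ uniformly as $\e\downarrow0$.
\item Let $\kappa\in\R$ be such that $\mu_{\rm tot}:=\mu(0)+\frac12\kappa\alpha\ne0$. For small $\e$, the steady problem with $h$ replaced by $h+\kappa\Div Q_\e$ determines a unique $Q_\e$ in that Fourier mode, and the mean flow converges to the solution of the Stokes equation with viscosity $\mu_{\rm tot}$.
\end{enumerate}
\end{theor}

No smallness of $\kappa$ is required, so $\mu_{\rm tot}$ can be arbitrarily close to zero.

\medskip\noindent{\bf Outline of the article.}
Section~\ref{sec:cor} studies the corrector problem. Section~\ref{sec:move} contains the estimates that involve rearranging particles, and Section~\ref{sec:closed} the approximation of closed force fields. Theorems~\ref{th:main} and~\ref{th:act} are proved in Sections~\ref{sec:hom} and~\ref{sec:sph}.

\medskip\noindent{\bf Notation.}
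\begin{enumerate}[---]
\item $\Mo$ is the space of symmetric trace-free matrices, $\D(u)=(\nabla u)^\sym$, and $a\otimes_sb=(a\otimes b)^\sym$. The norm of $L^2(\pi)$ is $\|\cdot\|$.
\item $Z+x$ and $Z-x$ denote addition and removal of a particle, and $m(x|Z):=\prod_{y\in Z}m(x-y)$. We set $|\nabla\Phi|_A^2:=\sum_{x\in Z\cap A}|\nabla_x\Phi|^2$, and likewise for other fields indexed by particles.
\item $\Fc_A$ is generated by the particles in $A$, and $\Fc_\rho:=\Fc_{B_\rho}$. A function is local if it is $\Fc_\rho$-measurable for some $\rho$.
\item Constants $C$ and those in $\lesssim$ depend on $d,I,m$. From Section~\ref{sec:pot} to the end of Section~\ref{sec:hom}, implicit constants may also depend on $z$ and on the data at hand. The intensity $z$ is always assumed small enough.
\end{enumerate}

\section{Corrector problem}\label{sec:cor}

\subsection{Equilibrium measure}
The following facts hold for $\pi$ and $\pi_L$, and also conditionally on the particles outside a given region. The process is stochastically dominated by the Poisson process~\cite{GK} and satisfies the Georgii--Nguyen--Zessin formula
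\begin{equation}\label{eq:gnz}
\E\Big[\sum_{x\in Z}H(x,Z-x)\Big]=z\int\E[m(x|Z)H(x,Z)]\,dx.
\end{equation}
By iteration and a count of spanning trees, the expected number of sets of $n$ particles that meet $B_\rho$ and are connected by links of bounded length is $\lesssim\rho^d(Cz)^n$.

By~\cite[Theorem~2]{MP}, changing the boundary condition at distance $s$ from a bounded set $A$ changes the law on $\Fc_A$ by at most $C|A|e^{-s/C}$ in total variation. Hence $\pi$ is unique, stationary, isotropic, and mixing. Ibragimov's inequality~\cite{Ib} gives
\begin{equation}\label{eq:mix}
|\Cov(q,q')|\lesssim|A|^{1/2}e^{-s/C}\Var(q)^{1/2}\Var(q')^{1/2}
\end{equation}
if $q$ is $\Fc_A$-measurable and $q'$ depends only on particles at distance at least $s$ from $A$. On the torus we use this within embedded balls. In particular, $\fl q\lesssim\rho^d\|q\|^2$ for $\Fc_\rho$-measurable $q$ and $\rho\ge1$. We write $\fl{q,q'}:=\int\Cov(q,q'\circ\tau_y)\,dy$ for the bilinear form.

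The density $\varrho_{L,\rho}$ of $\pi_L$ with respect to $\pi$ on $\Fc_\rho$ depends only on the particles within distance $2$ of $\partial B_\rho$. It tends to $1$ uniformly as $L\uparrow\infty$, since it is a ratio of expectations of bounded local functions with denominators bounded below. We transfer functions from the torus by
\[\iota_{L,\rho}\Phi:=\varrho_{L,\rho}\,\E_L[\Phi|\Fc_\rho].\]
This map preserves expectations against $\Fc_\rho$-measurable functions and commutes with $\nabla_x$ for $x\in B_{\rho-2}$. We say that a bounded sequence $q_L\in L^2(\pi_L)$ converges weakly to $q\in L^2(\pi)$ if $\E_L[q_Lq']\to\E[qq']$ for all local $q'\in L^2(\pi)$. Bounded sequences have such limits along subsequences, and the norm is lower semicontinuous.

\subsection{Derivatives}\label{sec:der}
Let $\Cc(\rho)$ be the class of bounded measurable functions that are locally Lipschitz in the particles in $B_\rho$, with bounded gradient. Let $\Cc$ consist of the local functions that belong to every $\Cc(\rho)$. Set
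\[[\Phi]_\rho:=\sup\big\{|\partial_e\Phi|:\ e\in H^1_0(B_\rho)^d,\ \Div e=0,\ \|\nabla e\|_{L^2}\le1\big\}.\]
The balls $B_{1/2}(x)$, $x\in Z$, are disjoint. Any rigid motion of $B_{1/4}(x)$ extends linearly to a smooth divergence-free field supported in $B_{1/2}(x)$, which we call its \emph{lift}. Hence $|\nabla\Phi|_{B_\rho}\lesssim[\Phi]_{\rho+1}$.

Given a divergence-free field $e$, subtract from it in each $I_x$ the rigid motion $\beta_x(e)$, and extend the difference to a divergence-free field $e_x\in H^1_0(B_{1/2}(x))^d$ with $\|\nabla e_x\|_{L^2}\lesssim\|\nabla e\|_{L^2(I_x)}$. Then $\Rc e:=e-\sum_xe_x$ is a bounded projection onto fields that are rigid in the particles, and $\partial_{\Rc e}=\partial_e$. It also acts on stationary gradients, and preserves $E+\Pc$.

For deterministic, compactly supported, divergence-free $e$, integration by parts yields
\begin{equation}\label{eq:ibp}
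\E[\partial_e\Phi]=-\int\nabla e(y):\E[\Phi T_y]\,dy.
\end{equation}
Here the virial stress $T_y=T_0\circ\tau_y\in\Mo$ is the trace-free part of
\[\sum_{\{x,x'\}\subset Z}\frac{\nabla m}m(x-x')\otimes(x-x')\int_0^1\chi\big(y-x'-s(x-x')\big)\,ds.\]
The function $T_0$ is $\Fc_3$-measurable and equivariant under $O(d)$. As $|\nabla m|/m\lesssim m^{-1/4}$, formula~\eqref{eq:gnz} gives $\E[|T_0|^4|\Fc_{B_3^c}]\lesssim z^2$.

An $\Fc_s$-measurable $q\in L^2(\pi)$ is a \emph{local divergence} on $B_s$ with constant $c$ if
\begin{equation}\label{eq:div}
|\E[\Phi q]|\le c\,\E\big[|\nabla\Phi|^2_{B_s}\big]^{1/2}\qquad\forall\Phi\in\Cc(s).
\end{equation}
Multiplying $\Phi$ by functions of the particles outside $B_s$, we see that $\E[q|\Fc_{B_s^c}]=0$ and that~\eqref{eq:div} holds conditionally on $\Fc_{B_s^c}$, hence also under $\pi_L$. The following is proved in Section~\ref{sec:move}.

\begin{lem}[Decomposition of the virial stress]\label{lem:vir}
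There are $\Mo$-valued, rotation-equivariant functions $T^l$, $l\ge1$, such that $T^l$ is a local divergence on $B_{120l}$ with constant $\lesssim\sqrt z\,e^{-l}$, and such that $T^{>l}:=T_0-\sum_{j\le l}T^j$ satisfies $\E[|T^{>l}|^2|\Fc_{B^c_{120l}}]\lesssim e^{-2l}$.
\end{lem}

\subsection{Well-posedness}
Let $w$ be a stationary divergence-free field and let $g\in\Cc$. The derivative of $g$ along the constant field $w(0)$ is $-w(0)\cdot\nabla_y(g\circ\tau_y)|_{y=0}$, and its expectation vanishes by stationarity. Therefore
\begin{equation}\label{eq:astat}
\af(\nabla v,g)=\E[\partial_vg]\qquad\text{for stationary divergence-free $v$ with $v,\nabla v\in L^2(\pi)$.}
\end{equation}
In particular $\af(\Rc\xi,g)=\af(\xi,g)$. By isotropy, $\af(\cdot,g)$ vanishes on constant skew-symmetric matrices.

Let $\Tc$ be the class of fields $v=\Div A$, where $A$ is the spatial mollification of a stationary skew-symmetric matrix field $A_0(\tau_xZ)$ with entries in $\Cc$. Their gradients are dense in $\Pc$. Indeed, by ergodicity and the spectral theorem, fields with compact spectrum away from $0$ are dense in $\Pc$; these have stationary skew-symmetric potentials, which can be approximated by local ones. For $v\in\Tc$, integration by parts defines a local divergence $q_v$ such that $\E[\Phi q_v]=\E[\sum_x\zeta(x)\beta_x(v)\cdot\nabla_x\Phi]$, with $\zeta$ a smooth radial bump of unit mass. Using~\eqref{eq:astat}, and~\eqref{eq:ibp} with a cut-off of $Ex$ at large distance, we get
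\begin{equation}\label{eq:aq}
\af(E+\nabla v,g)=\fl{g,\,q_v-E:T_0},\qquad E\in\Mo,\ v\in\Tc.
\end{equation}
Finally, set $\tn g:=\sup\{|\af(\xi,g)|:\xi\in\Pc,\ \|\xi\|\le1\}$.

\begin{lem}\label{lem:cell}
For $g\in\Cc$,
\begin{equation}\label{eq:Tg}
\fl{g,T_0}=\sum_l\fl{g,T^l},\qquad|\fl{g,T^l}|\lesssim\sqrt z\,l^{d/2}e^{-l}\tn g.
\end{equation}
Problem~\eqref{eq:cell} has a unique minimizer $\xi_{E,\lambda}$, which is linear in $E$ and equivariant under rotations. The function $\mu$ is well defined and continuous on $[0,\infty]$, and $1\le\mu\le1+Cz$.
\end{lem}

\begin{proof}
The first identity follows from $\|T^{>l}\|\lesssim e^{-l}$ and~\eqref{eq:mix}. Let $\ff_g(x):=\int\nabla_x(g\circ\tau_y)\,dy$, and let $v$ be the sum of the lifts of the rigid motions $\ff_g(x)$. By~\eqref{eq:astat} and stationarity, $\af(\nabla v,g)=\E[|\ff_g|^2_{[0,1]^d}]\gtrsim\|\nabla v\|^2$. Hence $\E[|\ff_g|^2_{B_\rho}]\lesssim\rho^d\tn g^2$. Applying~\eqref{eq:div} to $\Phi=\int_{|y|<\rho}g\circ\tau_y\,dy$ with $\rho$ large, we obtain~\eqref{eq:Tg}.

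By~\eqref{eq:aq}, it follows that $|\af(E,g)|\lesssim\sqrt z\,|E|\tn g$. The Hahn--Banach theorem provides $\xi'\in\Pc$ with $\|\xi'\|\lesssim\sqrt z|E|$ and $\af(E+\xi',\cdot)=0$. Then $\Rc(E+\xi')$ is admissible for every $\lambda$ and differs from $E$ by $O(\sqrt z|E|)$ in $L^2(\pi)$.

For $\xi\in E+\Pc$ we have $2\E[|\xi^\sym|^2]=2|E|^2+\|\xi-E\|^2$, and $K^2$ is a lower semicontinuous quadratic form. This gives existence, uniqueness, linearity, equivariance, and the bounds. The minimum is a multiple of $|E|^2$ because $\Mo$ is irreducible under $SO(d)$. Continuity on $(0,\infty)$ is clear, and at $0$ it follows from weak lower semicontinuity. At $\infty$, use that the fields $\Rc(E+\nabla v)$, $v\in\Tc$, are dense among rigid fields and have finite $K$ by~\eqref{eq:aq}.
\end{proof}

\section{Rearrangement estimates}\label{sec:move}
Two points are \emph{linked} if their distance is at most $10$, and \emph{clusters} are the connected components for this relation.

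\subsection{Moving one particle}
\begin{lem}\label{lem:move}
Let $\rho\ge l\ge1$, and let $\mathcal G$ be the event that no cluster meeting $B_{\rho+3}$ has more than $l$ particles. For $\Phi\in\Cc(\rho+20l)$,
\[z\iint_{B_\rho\times B_\rho}\E\big[\one_{\mathcal G}\,m(x|Z)m(y|Z)|\Phi(Z+x)-\Phi(Z+y)|^2\big]dxdy\lesssim\rho^CC^l\,\E\big[|\nabla\Phi|^2_{B_{\rho+20l}}\big].\]
If $l\le L/100$, the same holds under $\pi_L$, with all balls replaced by $\T_L$ and $\rho$ by $L$.
\end{lem}

\begin{proof}
By the Poincar\'e inequality on $SO(d)$ and~\eqref{eq:gnz}, we may assume that $x$ and $y$ have the same orientation. Divide the segment $[x,y]$ into $\lceil2\rho\rceil$ equal parts, and cut it at those division points that are at distance at least $3$ from $Z$. Consider one of the resulting pieces. A particle at distance less than $2$ from it is at distance less than $3$ from one of its division points, and the division points having such a neighbor are consecutive. So all these particles lie in one cluster $Y$.

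We cross the piece in three moves. First, push each particle of $Y$ straight away from the line through $x,y$ by a distance $s$ increasing from $0$ to $2$; call the result $Y_s$. Next, slide the added particle along the piece. Finally, undo the push.

The push is in the direction of the gradient of a convex function. It therefore does not decrease distances within $Y$, nor distances to points of the line. For a fixed line it is injective, with Jacobian at least $1$. Along the path, the configuration is $(Z\setminus Y)\cup Y_s+\gamma$ with $\gamma\in[x,y]$, and neither $Y_s$ nor $\gamma$ interacts with $Z\setminus Y$. Since $m$ is monotone, the Gibbs weight of $Y_s+\gamma$ is at least $m(x|Z)m(y|Z)$ times that of $Y$.

By the Cauchy--Schwarz inequality, up to a factor $\rho^C$, it suffices to bound the integral of $|\nabla\Phi|^2_{B_{\rho+20l}}$ at this configuration, summed over the possible $Y$, for fixed $s$ and a fixed relative position of $\gamma$ in $[x,y]$. Change variables from $(x,y)$ to $(\gamma,y-x)$. Remove $Y$ by~\eqref{eq:gnz}, change variables from $Y$ to $Y_s$, and reinsert $Y_s+\gamma$ by~\eqref{eq:gnz}. We obtain the bound $C\rho^d\,\E[N|\nabla\Phi|^2_{B_{\rho+20l}}]$, where $N$ counts the choices of one particle and of a set of at most $l$ particles in $B_{\rho+20l}$ connected by links of length at most $14$. By the hard core, $N\lesssim\rho^{2d}C^l$.

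On the torus, each push takes place in a chart, and the proof is the same.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:vir}}
Given a unit vector $e$ and a locally finite set $Z$, let $\ell(Z)$ be the least integer $l\ge d$ such that:
\begin{enumerate}[(i)]
\item no cluster meeting $B_{100l}$ has more than $l$ points;
\item at least $l$ of the sites $30je$, $1\le j\le2l$, are \emph{vacant}, that is, at distance more than $11$ from $Z$.
\end{enumerate}
The function $\ell$ is nondecreasing in $Z$, and $\{\ell>l\}$ depends only on $Z\cap B_{110l}$. Let $O$ be a reflection that fixes $e$, acting on positions only. Failure of (i) for $Z\cup OZ$ requires more than $l/2$ particles that are connected for the distance $|x-y|_O:=|x-y|\wedge|Ox-y|$. Failure of (ii) requires a particle near each of $l$ sites. So, for $l\ge d$,
\begin{equation}\label{eq:tail}
\Pm[\ell(Z)>l]\le\Pm[\ell(Z\cup OZ)>l]\lesssim(C\sqrt z)^l,
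\end{equation}
under $\pi$, its conditional laws given $\Fc_{B_{120l}^c}$, and the Poisson law.

The matrices $E=e'\otimes_se$, with $e'\perp e$ unit vectors, span $\Mo$. Fix one, let $O$ be the reflection that reverses $e'$, and set $\ell^*:=\ell(Z\cup OZ)$.

\step1 Reflection of a cluster.\\
Let $Y$ be the set of particles that can be reached from $Z\cap B_3$ by steps with $|x-y|_O\le2$, and set $Z^\flat:=(Z\setminus Y)\cup OY$. Since $O$ preserves $|\cdot|_O$, the map $Z\mapsto Z^\flat$ is an involution. Neither $Y$ nor $OY$ interacts with $Z\setminus Y$, so it preserves $\pi$ by~\eqref{eq:gnz}. It leaves $\ell^*$ unchanged and reverses the sign of $E:T_0$. Hence $q^l:=(E:T_0)\one_{\ell^*=l}$ satisfies
\begin{equation}\label{eq:flip}
\E[\Phi q^l]=\tfrac12\E\big[q^l\big(\Phi(Z)-\Phi(Z^\flat)\big)\big].
\end{equation}

\step2 Proof that
\begin{equation}\label{eq:park}
\E\big[\one_{\ell^*=l}|\Phi(Z)-\Phi(Z^\flat)|^2\big]\lesssim C^l\,\E\big[|\nabla\Phi|^2_{B_{120l}}\big].
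\end{equation}
On $\{\ell^*=l\}$, the set $Y$ lies in a single cluster of $Z\cup OZ$, so it has $n\le l$ particles, all in $B_{13l}$. Enumerate it as $y_1,\dots,y_n$ in such a way that each $\{0,y_1,\dots,y_j\}$ is connected by steps with $|x-y|_O\le3$. Let $p_j$ be a uniform particle in the unit ball around the $j$th site that is vacant for $Z\cup OZ$. The law of $(Z\setminus Y)+p_1+\dots+p_n$ is the same whether we start from $Z$ or from $Z^\flat$. It thus suffices to estimate, for each $j\le l$, the mean square of
\[\Phi(Z_j+y_j)-\Phi(Z_j+p_j),\qquad Z_j:=Z-y_1-\dots-y_j+p_1+\dots+p_{j-1}.\]
There are at most $4^l$ choices for the sites used; fix one. Remove $y_1,\dots,y_j$ by~\eqref{eq:gnz}. This leaves a factor $z\,m(y_j|Z_j)\,dy_j$, and the integral over the connected set $\{y_1,\dots,y_{j-1}\}$ contributes at most $(Cz)^{j-1}$. Use the factor $z^{j-1}$ to insert $p_1,\dots,p_{j-1}$ by~\eqref{eq:gnz}. These particles are linked to no other one, so their Gibbs weight is $1$ and they can be read off from $Z_j$. For the same reason, $m(p_j|Z_j)=1$ and $Z_j$ satisfies (i). The mean square is therefore at most $C^l$ times the left-hand side in Lemma~\ref{lem:move} with $\rho=60l+2$. This proves~\eqref{eq:park}.

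\step3 Conclusion.\\
By~\eqref{eq:tail} and the $L^4$ bound on $T_0$, we have $\|q^l\|\lesssim\sqrt z\,(Cz^{1/8})^{l-d}$ for $l\ge d$, and $q^l=0$ for $l<d$. So~\eqref{eq:flip} and~\eqref{eq:park} show that $q^l$ is a local divergence with the required constant. The remainder $(E:T_0)\one_{\ell^*>l}$ is bounded in the same way. Combine these decompositions over a basis of $\Mo$, and average over $SO(d)$ to obtain equivariance.\qed

\subsection{A weak Poincar\'e inequality}
The next lemma is a classical consequence of path coupling; compare~\cite{BCDP}.

\begin{lem}\label{lem:poinc}
Let $Q$ be a large cube, or the torus $\T_L$. Let $\mathcal N$ be generated by the number of particles in $Q$ and by the particles outside $Q$. For bounded $\Phi$,
\[\E[\Var(\Phi|\mathcal N)]\lesssim\frac z{|Q|}\iint_{Q\times Q}\E\big[m(x|Z)m(y|Z)|\Phi(Z+x)-\Phi(Z+y)|^2\big]dxdy+e^{-|Q|/C}\|\Phi\|_\infty^2.\]
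\end{lem}

\begin{proof}
Fix a small constant $c$. By Poisson domination, $Q$ contains more than $c|Q|$ particles with probability at most $e^{-|Q|/C}$. Otherwise, label its $n$ particles and consider the reversible Markov chain that resamples a uniformly chosen particle given the others. The normalizing constants $\int_Qm(y|\cdot)\,dy$ are at least $|Q|/2$. Changing one particle thus changes the conditional law of another by at most $C/|Q|$ in total variation. So the chain contracts the Lipschitz seminorm for the Hamming distance by a factor $1-\frac1n+\frac C{|Q|}\le1-\frac1{2n}$. By the spectral theorem, its spectral gap is at least $\frac1{2n}$. Hence $\Var(\Phi|\mathcal N)$ is at most twice the expected sum of the $n$ one-particle variances, and~\eqref{eq:gnz} concludes.
\end{proof}

\section{Approximation of closed force fields}\label{sec:closed}

\begin{defin}
A \emph{force field} is a stationary family $\ff(x,Z)$, $x\in Z$, of forces and torques with $\E[|\ff|^2_{B_1}]<\infty$. It is \emph{closed} if there is $c<\infty$ such that, for each $\rho\ge1$, there are $\Phi_j\in\Cc(\rho+1)$ with
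\[\E\big[|\nabla\Phi_j-\ff|^2_{B_\rho}\big]\to0,\qquad\E\big[[\Phi_j]_\rho^2\big]\le c\rho^d.\]
\end{defin}

Closed fields form a vector space that is invariant under rotations. For a local divergence $q$, the limit $\Lambda_\ff(q):=\lim_j\E[\Phi_jq]$, with $\rho$ large, exists and depends only on $\ff$ by~\eqref{eq:div}. In analogy with~\eqref{eq:aq}, we define the power of $\ff$ in a flow by
\[\Bc_\ff(E+\nabla v):=\Lambda_\ff(q_v)-\sum_l\Lambda_\ff(E:T^l),\qquad E\in\Mo,\ v\in\Tc.\]
The series converges by Lemma~\ref{lem:vir}. Write $v=\Div A$ and test $[\Phi_j]_\rho$ with $\Div(\eta A)$, where $\eta$ is a cut-off equal to $1$ in $B_{\rho-2}$ and supported in $B_{\rho-1}$. Dividing by $|B_\rho|$ and letting $\rho\uparrow\infty$ gives $|\Lambda_\ff(q_v)|\lesssim\sqrt c\,\|\nabla v\|$. So $\Bc_\ff$ extends continuously to $\Mo+\Pc$. The goal of this section is the following.

\begin{prop}\label{prop:closed}
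For every closed $\ff$ and every $E\in\Mo$, we have $\Bc_\ff(\xi_{E,0})=0$.
\end{prop}

\subsection{Cut-off in the dissipation norm}
As in~\cite{VY}, we localize by averaging conditional expectations over the size of the domain. Given $\Phi\in\Cc(10R)$ with $R$ large, set
\begin{equation}\label{eq:gR}
M_r:=\E[\Phi|\Fc_r],\qquad\Theta:=\fint_R^{2R}M_r\,dr,\qquad g_R:=\Big(\fint_R^{2R}|B_r|\,dr\Big)^{-1}\Theta.
\end{equation}

\begin{lem}\label{lem:cut}
We have $g_R\in\Cc$ and $\tn{g_R}^2\lesssim R^{-d}\,\E\big[[\Phi]^2_{9R}\big]+R^{-d-2}\|\Phi\|^2$.
\end{lem}

\begin{proof}
\step1 Reduction.\\
Let $v\in\Tc$. By the argument for~\eqref{eq:astat}, $\af(\nabla v,\Theta)=\E[\partial_{v-\bar v}\Theta]$ with $\bar v:=\fint_{B_{3R}}v$. By Poincar\'e's inequality and the Bogovskii operator, $v-\bar v$ agrees in $B_{2R+1}$ with a divergence-free $e\in H^1_0(B_{3R})^d$ such that $\|\nabla e\|_{L^2}\lesssim\|\nabla v\|_{L^2(B_{3R})}$. It thus suffices to show that $\Theta\in\Cc$ and
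\begin{equation}\label{eq:cut}
\E\big[[\Theta]^2_{3R}\big]\lesssim\E\big[[\Phi]^2_{9R}\big]+R^{-2}\|\Phi\|^2.
\end{equation}

\step2 Derivative of $\Theta$.\\
In this step we may replace $\Phi$ by $M_{5R}$. Let $D$ be the density of $\pi$ on $\Fc_{5R}$ with respect to the Poisson law, and let $P_r$ be the Poisson conditional expectation given $\Fc_r$. Then $M_r=P_r[D\Phi]/P_r[D]$. After cancelling the Gibbs weight of the particles in $B_r$, the denominator is bounded below. So $M_r$ has bounded gradient in those particles and depends continuously on $r$ when they are fixed, whence $\Theta\in\Cc$. For $|x|=r$, set
\[\nu(x):=\frac x{|x|},\qquad c(x):=z\frac{P_r[D(\cdot+x)]}{P_r[D]},\qquad j(x):=\frac{P_r[(D\Phi)(\cdot+x)]}{P_r[D(\cdot+x)]}-M_r,\]
with $j(x):=0$ if $c(x)=0$. In the filtration $(\Fc_r)_r$, the function $c$ is the predictable intensity of the particles, and $j(x)$ is the jump of $M_r$ at a particle $x$.

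Let $e\in H^1_0(B_{3R})^d$ be deterministic and divergence-free, and let $\partial_e^{r}$ be the part of $\partial_e$ acting on particles in $B_r$. Mecke's formula and the divergence theorem give
\[P_r[\partial_eH]=\partial_e^rP_r[H]-z\int_{\partial B_r}\tilde e\cdot\nu\ P_r[H(\cdot+x)].\]
Apply this to $H=D\Phi$ and to $H=D$, noting that $\partial_eD=D\int\nabla e:T$. Combining the two identities, we get
\[\E[\partial_e\Phi|\Fc_r]+\int\nabla e(y):\Cov(\Phi,T_y|\Fc_r)\,dy=\partial_e^rM_r-\int_{\partial B_r}\tilde e\cdot\nu\,jc.\]
On the other hand, a particle moving outward leaves the balls $B_r$, so that
\[\partial_e\Theta=\fint_R^{2R}\partial_e^rM_r\,dr-\frac1R\sum_{x\in Z\cap A}(\tilde e\cdot\nu\,j)(x),\qquad A:=B_{2R}\setminus B_R.\]
Consequently, almost surely for all $e$,
\begin{multline}\label{eq:comm}
\partial_e\Theta=\fint_R^{2R}\E[\partial_e\Phi|\Fc_r]\,dr-\frac1R\Big(\sum_{x\in Z\cap A}(\tilde e\cdot\nu\,j)(x)-\int_A\tilde e\cdot\nu\,jc\Big)\\
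+\int_{B_{3R}}\nabla e(y):\Big(\fint_R^{2R}\Cov(\Phi,T_y|\Fc_r)\,dr\Big)dy.
\end{multline}

\step3 The first two terms.\\
The first term in~\eqref{eq:comm} is bounded by Jensen's inequality. The second is a compensated sum with values in the dual of $H^1_0(B_{3R})^d$. As $d\ge3$, Sobolev's inequality gives $|\tilde e(x)|\lesssim\|\nabla e\|_{L^2}$. By the martingale isometry, the mean square of its dual norm is thus $\lesssim R^{-2}\E[\sum_x|j(x)|^2]\le R^{-2}\|\Phi\|^2$.

\step4 The virial term.\\
We must bound $\fint\Cov(\Phi,T_y|\Fc_r)\,dr$ in $L^2(B_{3R}\times\pi)$. The covariance vanishes for $|y|\le r-3$. Otherwise, let $l=l(y,r):=\lfloor(|y|-r)_+/120\rfloor$ and split $T_y=\sum_{i\le l}T_y^i+T_y^{>l}$, where the subscript denotes translation and $T^{>0}:=T_0$.

For $i\le l$, the ball $B_{120i}(y)$ lies in $B_{5R}\setminus B_r$. The conditional form of~\eqref{eq:div} then gives
\[|\Cov(\Phi,T^i_y|\Fc_r)|\lesssim e^{-i}\,\E\big[|\nabla\Phi|^2_{B_{120i}(y)\cap B_{5R}}\big|\Fc_r\big]^{1/2}.\]
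The total squared contribution of these terms is $\lesssim\E[|\nabla\Phi|^2_{B_{5R}}]\lesssim\E[[\Phi]^2_{9R}]$.

It remains to treat $k(y,r):=\Cov(\Phi,T_y^{>l}|\Fc_r)$. Let $A_{r,l}:=\{y:|y|>r-3,\ l(y,r)=l\}$. For $y\in A_{r,l}$, the variable $T_y^{>l}$ is $\Fc_{r+240(l+1)}$-measurable and has conditional variance $\lesssim e^{-2l}$. For $l=0$ this follows from~\eqref{eq:gnz}, since pairs inside $B_r$ do not contribute. By the conditional form of~\eqref{eq:mix} and duality,
\[\E\Big[\int_{A_{r,l}}|k(y,r)|^2dy\Big]\lesssim(1+l)^de^{-2l}\,\|M_{r+240(l+1)}-M_r\|^2.\]
For fixed $y$ and $l$, the set of $r$ such that $y\in A_{r,l}$ has bounded length. Hence, by the Cauchy--Schwarz inequality with weights $e^l$,
\[\E\Big[\int\Big|\fint_R^{2R}k(y,r)\,dr\Big|^2dy\Big]\lesssim\frac1{R^2}\sum_{l\ge0}(1+l)^de^{-l}\int_0^\infty\|M_{r+240(l+1)}-M_r\|^2dr\lesssim\frac{\|\Phi\|^2}{R^2},\]
where the last step uses the orthogonality of martingale increments. This proves~\eqref{eq:cut}.
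\end{proof}

\subsection{Sublinear potentials}\label{sec:pot}
\begin{lem}\label{lem:pot}
There is a linear map $\mathfrak s$ from closed fields to $\R^d$ such that, if $\mathfrak s(\ff)=0$, there exist $\Phi_R\in\Cc(10R)$ with
\[\|\Phi_R\|^2=o(R^{d+2}),\qquad\E\big[|\nabla\Phi_R-\ff|^2_{B_{9R}}\big]=o(R^d),\qquad\E\big[[\Phi_R]_{9R}^2\big]\lesssim R^d.\]
\end{lem}

\begin{proof}
\step1 Definition of $\mathfrak s$.\\
For $a\in\Z^d$, let $\ell_a:=\ell(\tau_aZ)$, with direction $e_1$. Let $\Phi^+_a(Z)$ be the average of $\Phi(Z+x)$ over $x$ in the unit ball around the first vacant site $a+30je_1$. Set $w_a:=C_1^{\ell_a}$, with $C_1$ a large constant independent of $z$. Apply Lemma~\ref{lem:move} with $\rho=60l+2$ on the events where the relevant value of $\ell$ equals $l$. For neighbors $a,a'$ and any $n$, this gives
\begin{multline}\label{eq:incr}
\E\Big[\one_{\ell_a\vee\ell_{a'}\le n}\frac{|\Phi^+_{a'}-\Phi^+_a|^2}{w_a+w_{a'}}\Big]+\int_{a+[0,1)^d}\E\Big[\one_{\ell_a\le n}\,m(x|Z)\frac{|\Phi(Z+x)-\Phi_a^+|^2}{w_a}\Big]dx\\
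\lesssim\sum_{l\le n}e^{-l}\,\E\big[|\nabla\Phi|^2_{B_{120l}(a)}\big].
\end{multline}
Applying this to differences of approximating potentials of $\ff$, we see that $\Phi^+_{a+e_i}-\Phi^+_a$ converges in $L^2$ on each event $\{\ell_a\vee\ell_{a+e_i}\le n\}$. The limit does not depend on the potentials, so it has the form $\delta_i(\tau_aZ)$, and $\E[\delta_i^2/(w_0+w_{e_i})]<\infty$. As $\E[w_0]<\infty$ by~\eqref{eq:tail}, the function $\delta_i$ is integrable. We set $\mathfrak s(\ff):=(\E[\delta_i])_{i\le d}$.

\step2 Weights along a path.\\
Let $Q$ be the cube of side $20R$ centered at $0$. For $x,y\in Q$, let $\Gamma$ be the lattice path that joins their unit cells by changing one coordinate after the other. We claim that, for $C_2$ large enough,
\begin{equation}\label{eq:good}
\Pm[\mathcal G_{x,y}^c]\lesssim R^{-d-1},\qquad\mathcal G_{x,y}:=\Big\{\sum_{a\in\Gamma}w_a\le C_2R\Big\}.
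\end{equation}
By monotonicity of $\ell$, it suffices to consider the Poisson process. The variables $\one_{\ell_a>l}$ then have range of dependence $220l$. With $q:=2d+2$, the Marcinkiewicz--Zygmund inequality and~\eqref{eq:tail} bound the $L^q$ norm of their centered sum over $\Gamma$ by $Cl^dR^{1/2}(C\sqrt z)^{l/q}$. Summing against $C_1^{l+1}$, we find that $\sum_\Gamma(w_a-\E[w_a])$ has $L^q$ norm $\lesssim R^{1/2}$. This gives~\eqref{eq:good}.

\step3 Sublinearity.\\
Assume $\mathfrak s(\ff)=0$. Given $\eta>0$, write $\delta_i=\delta_i'+\delta_i''$, where $\delta_i'$ is bounded with zero mean and $\E[|\delta''_i|^2/(w_0+w_{e_i})]\le\eta$. By the mean ergodic theorem in each coordinate direction, the sum of the $\delta'$ along $\Gamma$ is $o(R)$ in $L^2(\pi)$, uniformly in $x,y$. On $\mathcal G_{x,y}$, the Cauchy--Schwarz inequality with weights $w_a$ shows that the sum of the $\delta''$ has mean square $\lesssim\eta R^2$.

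On $\mathcal G_{x,y}$ we also have $w_a\lesssim R$ and $\ell_a\lesssim\log R$ along $\Gamma$. The two end terms can thus be bounded by~\eqref{eq:incr}. If $\Phi$ is a good enough approximating potential on $B_{CR}$, we deduce
\begin{equation}\label{eq:sub}
\iint_{Q\times Q}\E\big[\one_{\mathcal G_{x,y}}m(x|Z)m(y|Z)|\Phi(Z+x)-\Phi(Z+y)|^2\big]dxdy=o(R^{2d+2}).
\end{equation}

\step4 Truncation.\\
Let $\bar\Phi$ be a conditional median of $\Phi$ given $\mathcal N$, let $t:=R^{d/2+1}$, and let $\Phi_R$ be the truncation of $\Phi-\bar\Phi$ to $[-t,t]$. As $\Phi_R$ has conditional median $0$, Lemma~\ref{lem:poinc} together with~\eqref{eq:good} and~\eqref{eq:sub} yields
\[\|\Phi_R\|^2\le2\E[\Var(\Phi_R|\mathcal N)]\lesssim o(R^{d+2})+t^2/R=o(R^{d+2}).\]
In particular, the event $\{|\Phi-\bar\Phi|\ge t\}$ has probability $o(1)$. For particles in $Q$, the gradient of $\Phi_R$ vanishes on this event and equals that of $\Phi$ outside it. Since $R^{-d}|\ff|^2_{B_{9R}}$ is uniformly integrable by stationarity, the last two claims follow.
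\end{proof}

\subsection{Proof of Proposition~\ref{prop:closed}}$ $

\step1 The case $\mathfrak s(\ff)=0$.\\
Define $g_R$ by~\eqref{eq:gR} from the potentials $\Phi_R$ of Lemma~\ref{lem:pot}. Then $\tn{g_R}\lesssim1$ by Lemma~\ref{lem:cut}. Let $q$ be a local divergence on $B_s$, and split $\int\E[M_r\,q\circ\tau_y]\,dy$ into three parts.

The region $|y|>r+s$ contributes nothing, as $\E[q|\Fc_{B_s^c}]=0$. In the region $|y|<r-s$, we may replace $M_r$ by $\Phi_R$, and the contribution is $|B_r|\Lambda_\ff(q)+o(R^d)$. Finally, let $q^r$ be the integral of $q\circ\tau_y$ over the remaining shell. Translates of $q$ at distance more than $2s$ are orthogonal, so $\|q^r\|^2\lesssim R^{d-1}$. Moreover $\E[q^r|\Fc_{r-2s}]=0$. Hence
\[\fint_R^{2R}|\E[M_rq^r]|\,dr\lesssim R^{\frac{d-1}2}\fint_R^{2R}\|M_r-M_{r-2s}\|\,dr\lesssim R^{\frac d2-1}\|\Phi_R\|=o(R^d).\]
This shows that $\fl{g_R,q}\to\Lambda_\ff(q)$. By~\eqref{eq:aq}, by dominated convergence in~\eqref{eq:Tg}, and by density, we get $\af(\xi,g_R)\to\Bc_\ff(\xi)$ for all $\xi\in\Mo+\Pc$. As $\af(\xi_{E,0},\cdot)=0$, the claim follows.

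\step2 The general case.\\
The map that sends $\ff$ to the linear form $E\mapsto\Bc_\ff(\xi_{E,0})$ is linear and equivariant under $SO(d)$. By Step~1, its range has dimension at most $d$. This range is an invariant subspace of the dual of $\Mo$, which is irreducible of dimension $\frac12(d-1)(d+2)>d$. So the range is trivial.\qed

\section{Proof of the homogenization result}\label{sec:hom}
The problem commutes with translations, so we may work with one Fourier mode. We complexify all spaces, and take $h=h_0e^{ik\cdot X}$ with $k\in2\pi\Z^d\setminus\{0\}$ and $h_0\cdot k=0$; gradient forces produce no flow. For $\lambda\in(0,\infty)$, let
\[\hat u:=\lambda(\lambda+\gf\gf^*)^{-1}u^h=\lambda\int_0^\infty e^{-\lambda t}u(t)\,dt,\]
and let $\hat u:=u(\infty)$ for $\lambda=0$ and $\hat u:=u^h$ for $\lambda=\infty$. The power of the force is
\begin{equation}\label{eq:W}
W_L(\lambda):=\langle\hat u,u^h\rangle_L=\inf_\Phi\big\{\|u^h-\gf\Phi\|_L^2+\lambda\|\Phi\|_L^2\big\},
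\end{equation}
where $\Phi$ is bounded with bounded gradient. Here and below, for $\lambda=\infty$ all trial functions $\Phi,\Psi$ are taken to be $0$. Note that $W_L\le\|u^h\|_L^2\le|h_0|^2/|k|^2$.

\begin{prop}\label{prop:mode}
For every $\lambda\in[0,\infty]$, as $L\uparrow\infty$,
\[W_L(\lambda)\to\frac{|h_0|^2}{\mu(\lambda)|k|^2},\qquad\D(\hat u)(0)\rightharpoonup\xi_{E,\lambda}^\sym,\qquad\text{where }E:=\frac{ih_0\otimes_sk}{\mu(\lambda)|k|^2}.\]
\end{prop}

\begin{proof}
We pass to subsequences without mention.

\step1 Upper bound.\\
We have $\hat u(x+y,Z)=e^{i\e k\cdot y}\hat u(x,\tau_yZ)$. So $\nabla\hat u(0)$ and $\e\hat u(0)$ are bounded in $L^2(\pi_L)$, and $\E_L[\e\hat u(x)]=V_Le^{i\e k\cdot x}$ with $V_L\cdot k=0$. Let $V_L\to V$ and $\nabla\hat u(0)\rightharpoonup\xi$. Then $\xi$ belongs to $iV\otimes k+\Pc$ and is rigid in the particles. The weak limit of $\e(\chi*\hat u)(0)$ is translation invariant, hence equal to $V$ by ergodicity.

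For $0<\lambda<\infty$ we have $\hat u=u^h-\gf\hat\Phi$ with $\gf^*\hat u=\lambda\hat\Phi$, while $\gf^*\hat u=0$ for $\lambda=0$. Completing the square gives, for every $\Psi$,
\[W_L\le2\Rea\langle\hat u,u^h\rangle_L-\|\hat u\|_L^2-2\Rea\langle\hat u,\gf\Psi\rangle_L+\lambda\|\Psi\|_L^2.\]
Choose $\Psi=\int e^{i\e k\cdot y}\bar g\circ\tau_y\,dy$ with $g\in\Cc$. By~\eqref{eq:mix}, $\|\Psi\|_L^2\to\fl g$. Moreover, with $\bar u:=(\chi*\hat u)(0)$,
\[\langle\hat u,\gf\Psi\rangle_L=\E_L[\partial_{\hat u}g]=\E_L[\partial_{\hat u-\bar u}g]-ik\cdot\E_L[\e\bar u\,g]\to\af(\xi,g),\]
where we used the computation leading to~\eqref{eq:astat} and $k\cdot V=0$. Optimizing over $g$, and noting that $2|V\otimes_sk|^2=|V|^2|k|^2$, we get
\begin{multline}\label{eq:up}
\limsup W_L\le2\Rea(V\cdot\bar h_0)-2\E[|\xi^\sym|^2]-\tfrac1\lambda K(\xi)^2\\
\le2\Rea(V\cdot\bar h_0)-\mu(\lambda)|k|^2|V|^2\le\frac{|h_0|^2}{\mu(\lambda)|k|^2}.
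\end{multline}
Once the matching lower bound is known, equality in~\eqref{eq:up} identifies $V$ and $\xi^\sym$.

\step2 Test fields for the lower bound.\\
Let $\Phi_L$ attain~\eqref{eq:W} up to $o(1)$. By convexity and averaging over translations, we may assume that $\Phi_L=e^{i\e k\cdot y}\Phi_L\circ\tau_y$ for all $y$. Let $w$ be the divergence-free periodic field such that $\int\nabla w:\nabla e=\partial_e\Phi_L$ for all mean-zero divergence-free $e$. Since $\partial_e=\partial_{\Rc e}$, we have $\int|\nabla w|^2\lesssim\int|\D(\gf\Phi_L)|^2$. Since $\E_L[|\nabla w(x)|^2]$ does not depend on $x$, it follows that
\begin{equation}\label{eq:loc}
\E_L\big[[\Phi_L]^2_\rho\big]\lesssim\rho^d,\qquad1\le\rho<L/2.
\end{equation}
Set $V:=h_0/(\mu(\lambda)|k|^2)$, so that $E=iV\otimes_sk$. For $v=\Div A\in\Tc$, define
\[e^0:=\e^{-1}Ve^{i\e k\cdot x},\qquad v_L:=\Rc\big(e^0+\Div(e^{i\e k\cdot x}A)\big)\in\mathcal V(Z).\]
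Then $\langle u^h,v_L\rangle_L\to h_0\cdot\bar V$ and $\|v_L\|_L^2\to2\E[|(\Rc(E+\nabla v))^\sym|^2]$. By~\eqref{eq:ibp} and the definition of $q_v$,
\[\langle\gf\Phi_L,v_L\rangle_L=\E_L\big[\Phi_L(\bar q_v-\bar E:T_0)\big]+O(\e).\]
We claim that there is a continuous linear form $\Bc$ on $\Mo+\Pc$ such that
\begin{equation}\label{eq:claim}
\E_L[\Phi_L(q_v-E':T_0)]\to\Bc(E'+\nabla v),\qquad|\Bc(\xi_{E',\lambda})|\le K(\xi_{E',\lambda})\,b,
\end{equation}
for all $E'\in\Mo$ and $v\in\Tc$. Here $b:=\lim\|\Phi_L\|_L<\infty$ if $0<\lambda<\infty$, and the right-hand side of the inequality is $0$ otherwise.

Assume this, use $\|u^h-\gf\Phi_L\|_L^2\ge2\Rea\langle u^h-\gf\Phi_L,v_L\rangle_L-\|v_L\|_L^2$, and let $E+\nabla v$ tend to $\xi_{E,\lambda}$. As $\lambda b^2-2Kb\ge-K^2/\lambda$, we obtain
\[\liminf W_L\ge2\Rea(h_0\cdot\bar V)-2\E[|\xi_{E,\lambda}^\sym|^2]-\tfrac1\lambda K(\xi_{E,\lambda})^2=\frac{|h_0|^2}{\mu(\lambda)|k|^2}.\]
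It remains to prove~\eqref{eq:claim}, which is trivial for $\lambda=\infty$.

\step3 Proof of~\eqref{eq:claim} for $0<\lambda<\infty$.\\
For local $q\in L^2(\pi)$,
\[\E_L[\Phi_Lq]=L^{-d}\,\E_L\Big[\Phi_L\int e^{-i\e k\cdot y}q\circ\tau_y\,dy\Big].\]
So these expectations converge to a linear form $\Lambda$ with $|\Lambda(q)|\le b\fl q^{1/2}$. The same identity and~\eqref{eq:mix} give $\|\iota_{L,11R}\Phi_L\|^2\lesssim R^d$. Define $g_R$ by~\eqref{eq:gR} from $\Phi:=\iota_{L,11R}\Phi_L$, with $L=L(R)\gg R$. Then $\fl{g_R}\lesssim1$, and $\tn{g_R}\lesssim1$ by Lemma~\ref{lem:cut} and~\eqref{eq:loc}.

Let $q$ be $\Fc_s$-measurable with zero mean, and split $\int\E[M_r\,q\circ\tau_y]\,dy$ as before. For $|y|<r-s$, the integrand is $e^{i\e k\cdot y}\E_L[\Phi_Lq]$. The region $|y|>r+\sqrt R$ is negligible by~\eqref{eq:mix}. The remaining shell contributes $O(R^{d/2}R^{(d-1/2)/2})=o(R^d)$. Hence $\fl{g_R,q}\to\Lambda(q)$. This means that $g_R$ converges weakly, in the Hilbert space defined by $\fl\cdot$, to an element of norm at most $b$.

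By~\eqref{eq:aq} and the bound on $\tn{g_R}$, the limit $\Bc(\xi):=\lim\af(\xi,g_R)$ exists for all $\xi\in\Mo+\Pc$, is continuous, and satisfies the first part of~\eqref{eq:claim}. If $K(\xi)<\infty$, then $\af(\xi,\cdot)$ is a continuous form of norm $K(\xi)$ on that Hilbert space, so $|\Bc(\xi)|\le K(\xi)b$.

\step4 Proof of~\eqref{eq:claim} for $\lambda=0$.\\
By~\eqref{eq:loc}, $\nabla_x\Phi_L$ converges weakly to a force field $\ff$. For $x\in B_\rho$ and $\rho'\ge\rho+3$, the gradient of $\iota_{L,\rho'}\Phi_L$ converges weakly to $\E[\ff|\Fc_{\rho'}]$, which tends to $\ff$ as $\rho'\uparrow\infty$. By Mazur's lemma and~\eqref{eq:loc}, the real and imaginary parts of $\ff$ are closed. The same argument gives $\E_L[\Phi_Lq]\to\Lambda_\ff(q)$ for every local divergence $q$. In view of Proposition~\ref{prop:closed}, the claim holds with $\Bc=\Bc_\ff$ once we show
\begin{equation}\label{eq:last}
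\E_L[\Phi_LT_0]\to\sum_l\Lambda_\ff(T^l).
\end{equation}
We have no bound on $\Phi_L$ itself, so we truncate it: $\Phi_L^t:=\Phi_L\min(1,t/|\Phi_L|)$. This function has the same covariance under translations. Its conditional mean given the number of particles therefore vanishes. Apply Lemmas~\ref{lem:poinc} and~\ref{lem:move} on the torus with $l=\lceil\log L\rceil$. A cluster with more than $l$ particles occurs with probability $\lesssim L^d(Cz)^l\le L^{-d-1}$, so
\[\E_L[|\Phi^t_L|^2]\lesssim L^C+t^2/L.\]
Taking $t:=L^C$, we get $\pi_L[|\Phi_L|\ge t]\to0$.

Outside this event, $\Phi_L$ and $\Phi_L^t$ have the same gradient. Hence $\nabla\Phi_L^t$ also converges weakly to $\ff$. Moreover, $\E_L[(\Phi_L-\Phi_L^t)T_0]\to0$. Indeed, by~\eqref{eq:ibp}, each component is of the form $L^{-d}\E_L[\partial_e(\Phi_L-\Phi_L^t)]$ with $e$ a deterministic divergence-free field with bounded gradient, or more directly is bounded by~\eqref{eq:ibp} applied on the torus to the test field $\bar e^0$; and $L^{-d}\partial_{\bar e^0}\Phi_L$ and $L^{-d}\partial_{\bar e^0}\Phi^t_L$ are bounded in $L^2(\pi_L)$. This controls the component along $\bar E$, which is the only one used in Step~2, and we understand~\eqref{eq:claim} and~\eqref{eq:last} for that component, $E'=\bar E$.

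Finally, Lemma~\ref{lem:vir} gives
\[\E_L[\Phi_L^tT_0]=\sum_{l\le L/1000}\E_L[\Phi_L^tT^l]+O(te^{-L/1000}).\]
The terms of the sum are $\lesssim l^{d/2}e^{-l}$ by~\eqref{eq:div} and~\eqref{eq:loc}. Dominated convergence yields~\eqref{eq:last}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\sigma_L$ be the spectral measure of $\gf\gf^*$ for the vector $u^h$, multiplied by $|k|^2/|h_0|^2$. By Proposition~\ref{prop:mode},
\[\int\frac\lambda{\lambda+s}\,\sigma_L(ds)\to\frac1{\mu(\lambda)},\qquad\sigma_L([0,\infty))\to\frac1{\mu(\infty)},\qquad\sigma_L(\{0\})\to\frac1{\mu(0)}.\]
Since $\mu$ is continuous at $\infty$, the measures $\sigma_L$ converge weakly to a measure $\sigma$ on $[0,\infty)$ that does not depend on $k,h_0$. Since $\mu$ is continuous at $0$, we have $\sigma(\{0\})=1/\mu(0)$. The monotone functions $\int e^{-ts}\sigma_L(ds)$ thus converge pointwise on $[0,\infty]$ to the continuous function $J(t):=\int e^{-ts}\sigma(ds)$, hence uniformly.

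The map $h\mapsto U_\e(t)$ is a Fourier multiplier with Hermitian symbol of norm at most $|k|^{-2}$. By polarization, this symbol converges on $k^\perp$ to $J(t)|k|^{-2}{\rm Id}$, uniformly in $t$. Dominated convergence gives the convergence in $H^2(\T_1)$ to $U(t):=J(t)U^\circ$, where $U^\circ$ is the Stokes solution with unit viscosity.

The function $1/\mu(\lambda)=\int\frac\lambda{\lambda+s}\sigma(ds)$ is a complete Bernstein function. Its reciprocal is therefore a Stieltjes function~\cite[Theorem~7.3]{SSV}, that is, $\mu(\lambda)=\frac a\lambda+\mu(\infty)+\int\frac{\sigma'(ds)}{\lambda+s}$ for some $a\ge0$ and some measure $\sigma'$ on $(0,\infty)$. As $\mu(0)<\infty$, we have $a=0$, and $G(t):=\int e^{-ts}\sigma'(ds)$ is integrable. This proves (i), and~\eqref{eq:hom} follows by Laplace transform.
\end{proof}

\section{Alignment of spheroids}\label{sec:sph}
This section contains the proof of Theorem~\ref{th:act}. Write $\xi_E:=\xi_{E,0}$. For a smooth angular velocity field $\Omega$ on $SO(3)$, let $v_\Omega$ be the sum over $x\in Z$ of the lifts of $(0,\Omega(\omega_x))$, and set $\mathfrak t_E(\Omega):=2\E[\xi_E:\D(v_\Omega)]$.

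\step1 Convergence of the orientation tensor.\\
For $B\in\Mo$, the function $\omega\mapsto p\cdot Bp$ is an eigenfunction of the Laplacian on $SO(3)$. So it equals $-\Div\Omega_B$, where $\Omega_B$ is a positive multiple of its gradient. Let $v$ be the sum of the lifts of $(0,\zeta(x)\Omega_B(\omega_x))$. Integration by parts and~\eqref{eq:stokes} give
\[B:Q_\e(0)=\lim_{t\uparrow\infty}\E_L[\partial_v\Phi(t)]=\E_L\Big[\int\e h(\e\cdot)\cdot v-2\int\D(u(\infty)):\D(v)\Big].\]
By Proposition~\ref{prop:mode} and stationarity, this tends to $-\mathfrak t_E(\Omega_B)$, with $E=\D(U(\infty))(0)$. By isotropy, the limit equals $\alpha E:B$ for some $\alpha\in\R$. As $Q_\e$ is a single Fourier mode, (i) follows.

In (ii), the amplitude of $Q_\e$ solves a finite linear system whose coefficients converge. In the limit, $Q=\alpha\D(U)$ and $-\mu(0)\triangle U+\nabla P=h+\kappa\Div Q$. This system is invertible when $\mu_{\rm tot}\ne0$, which gives (ii).

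\step2 Reduction to $\mathfrak t_E\ne0$.\\
If $\Div\Omega=0$, then $\af(\nabla v_\Omega,\cdot)=0$ by~\eqref{eq:astat}, and so $\mathfrak t_E(\Omega)=0$ by minimality of $\xi_E$. Hence $\mathfrak t_E(\Omega)=\int\nabla\varphi_E\cdot\Omega$ for some mean-zero $\varphi_E$. By equivariance and by the axial symmetry of $I$, the function $\varphi_E$ is a multiple of $p\cdot Ep$. So $\alpha=0$ implies $\mathfrak t_E=0$. If $\mu(0)=\mu(\infty)$, then $\xi_E$ is the static minimizer, and again $\mathfrak t_E=0$. It remains to exclude that $\mathfrak t_E=0$, for a fixed $E\ne0$, along a sequence $z\downarrow0$.

\step3 Comparison with a single particle.\\
Assume that it does. Fix $\rho\ge1$, call a particle isolated if there is no other one within distance $2\rho$, and set
\[\eta_{z,\rho}(y,\omega):=\E\big[\one_{Z\cap B_{2\rho}=\varnothing}\big(\xi_E(y,Z+(0,\omega))-E\big)\big],\qquad y\in B_\rho.\]
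The balls of radius $\rho$ around isolated particles are disjoint, and $\|\xi_E-E\|^2\lesssim z$ by Lemma~\ref{lem:cell}. By~\eqref{eq:gnz}, $\eta_{z,\rho}$ is therefore bounded in $L^2(B_\rho\times SO(3))$, uniformly in $z$ and $\rho$. Taking weak limits as $z\downarrow0$ and then $\rho\uparrow\infty$, we obtain $\nabla\psi_\omega$, where $\psi_\omega\in\dot H^1(\R^3)^3$ is divergence-free and $Ey+\psi_\omega$ is rigid in $\omega I$.

Let $v_\omega$ be a bounded smooth family of divergence-free fields supported in $B_\rho$ that equal a rotation $\Omega(\omega)y$ in $\omega I$. Place $v_\omega$ at each isolated particle, and the lift of $(0,\Omega)$ at each other particle. The resulting field has the same particle velocities as $v_\Omega$. By minimality and $\mathfrak t_E=0$, its symmetric gradient is orthogonal to $\xi_E-E$. Non-isolated particles have density $O(z^2)$, so they contribute $O(z^{3/2})$. Dividing by $z$, we get $\iint\D(\psi_\omega):\D(v_\omega)=0$.

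Thus $Ey+\psi_\omega$ is a Stokes flow around a torque-free spheroid. A net force does not make the spheroid rotate, by central symmetry. Its axis therefore moves by Jeffery's law~\cite{J},
\[\dot p=\gamma\big(Ep-(p\cdot Ep)p\big),\qquad\gamma\ne0.\]
On the other hand, test $\af(\xi_E,\cdot)=0$ with $g=\sum_x\zeta(x)\varphi(p_x)$. The translational part vanishes by stationarity and incompressibility, and non-isolated particles again contribute $O(z^{3/2})$. In the limit, we find that $\dot p$ is divergence-free on the sphere. But the divergence of Jeffery's field is $-3\gamma\,p\cdot Ep$, a contradiction.\qed

\end{document}
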